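\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\d{{\rm d}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\dist{\mathop{\rm dist}}
\def\SU{\mathop{\rm SU}}
\def\I{\mathcal I}
\begin{document}
\title{Codimension one singularities of\\ special Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joyce predicted that a generic special Lagrangian fibration of an almost Calabi--Yau 3-fold has singular fibres in codimension one, modelled on the Harvey--Lawson $T^2$-cone. We determine the singular fibres in codimension one, assuming that they are irreducible and form a bi-Lipschitz family, but assuming nothing about their singularities. Each is a 3-torus with finitely many parallel circles collapsed, and its singular tangent cones are multiplicity one cones on tori. This holds for all K\"ahler metrics, including Ricci-flat ones. If the family survives all small changes of the K\"ahler form, these cones must be the Harvey--Lawson cone. Conversely, Joyce's model survives together with the fibration around it, which proves a precise form of his conjecture.
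\end{abstract}

\section{Introduction}\label{s1}

The SYZ Conjecture \cite{SYZ} proposes that mirror Calabi--Yau 3-folds carry dual fibrations by special Lagrangian (SL) 3-tori. Near a polarized maximal degeneration such a fibration is now known to exist on a set of almost full volume, by work of Li \cite{Li} and Blum and Liu \cite{BL}. Much less is known about the {\it singular fibres}.

Gross \cite{Gro} showed that the singular fibres of a {\it smooth} SL fibration have codimension at least two. Joyce \cite{J} argued that generic fibrations are not smooth. He wrote down locally Lipschitz SL fibrations $F,F'$ of $\C^3$ whose singular fibres have codimension one, and are translates of $\pm C$, where
\[
C=\bigl\{(z_1,z_2,z_3)\in\C^3:|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\bigr\}
\]
is the cone of Harvey and Lawson \cite{HL}. He conjectured \cite[Conj.~5.5]{J} that $F,F'$ are generic local models for codimension one singularities.

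This raises two questions. Does the model really persist as a {\it fibration}, with disjoint fibres, when the metric is perturbed? And can anything else happen in codimension one? The second question looks hard, since SL singularities are not classified. There are SL cones in $\C^3$ on surfaces of arbitrarily large genus \cite{HK}, and a priori a fibre could also have branch points or a fractal singular set.

We answer both questions for fibres lying on a {\it wall}. This means a 2-parameter family of irreducible singular fibres over which the fibration is a bi-Lipschitz product (Definition \ref{wall}).

\begin{thmA}
Let $X$ be a fibre on a wall of an SL fibration of an almost Calabi--Yau $3$-fold. Then $X$ has finitely many singular points. At each of them the tangent cone is unique, has multiplicity one, and is the cone on a disjoint union of embedded $2$-tori. The nonsingular part of $X$ is homeomorphic to $(T^2\setminus\{n\text{ points}\})\times S^1$.
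\end{thmA}

So $X$ is $T^3$ with $n$ parallel circles collapsed to points, as Joyce expected, though Theorem A allows some of these points to coincide. No genericity is needed here. We call a wall {\it generic} if it survives all small changes of the K\"ahler form in its class (Definition \ref{generic}).

\begin{thmB}
On a generic wall, the tangent cone at every singular point of every fibre is $\SU(3)$-congruent to $C$.
\end{thmB}

In \cite{J} the meaning of `local model' is deliberately left open. We make it precise in Definition \ref{nondeg}, where a fibre is called {\it nondegenerate} if its singularities and infinitesimal deformations look like those of a singular fibre of $F$ or $F'$. The following is stated fully as Theorem \ref{main}.

\begin{thmC}
A nondegenerate fibre $X$ has a neighbourhood which, for every nearby almost Calabi--Yau structure satisfying the necessary cohomological conditions, is covered by an SL fibration with codimension one discriminant. Near each singular point this fibration is topologically conjugate to $F$ or $F'$.
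\end{thmC}

Thus Theorem C proves a form of Joyce's conjecture, and Theorems A and B give the converse.

Here is the closest earlier work. Joyce \cite{J2,J5} showed that SL 3-folds with cone $C$ persist and can be desingularized, and our gluing construction follows his. Imagi \cite{Ima} proved that, for one singular point, gluing gives all nearby nonsingular SL 3-folds. What is new in Theorem C is that the resulting 3-folds are disjoint and fill an open set. The idea of proving this by controlling infinitesimal deformations near the singular points was used for Cayley fibrations by Englebert \cite{Eng}. Theorem B uses Haskins' classification of stable $T^2$-cones \cite{Ha2}. The main new observation, behind Theorem A, is that the fibres on a wall sweep out a hypersurface which {\it bounds}. This excludes higher multiplicity.

Section \ref{s2} collects background material. Theorems A, B and C are proved in \S\ref{s3}, \S\ref{s4} and \S\ref{s5}, and \S\ref{s6} says what remains open.

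\section{Special Lagrangian geometry}\label{s2}

\subsection{SL cycles and their singularities}

An {\it almost Calabi--Yau $3$-fold} $(M,J,\omega,\Omega)$ is a compact K\"ahler 3-fold, with metric $g$, and a nowhere vanishing holomorphic 3-form $\Omega$. There is a function $\psi>0$ for which $\Re\Omega$ has comass one in $\psi^2g$. An {\it SL cycle} is an integral 3-current without boundary calibrated by $\Re\Omega$. We write $\omega',\Omega'$ for the flat structure on $\C^3$.

If $X$ is the support of an SL cycle, $X'$ denotes the set of points near which $X$ is a submanifold. By Almgren \cite{Alm}, $X\setminus X'$ has Hausdorff dimension at most one. We call $X$ {\it irreducible} if $X'$ is connected, and then write $[X]$ for the SL cycle with multiplicity one. We use freely the monotonicity formula, Allard's theorem \cite{All}, and the basic theory of currents \cite{Fed}.

A normal field $v$ on $X'$ corresponds to the 1-form $\alpha=\omega(v,\cdot)|_{X'}$. By McLean \cite{McL}, it is an infinitesimal SL deformation when $\d\alpha=\d^*(\psi^3\alpha)=0$. We then call $\alpha$ {\it harmonic}. Put $Pu=\d^*(\psi^3\d u)$, and let $\I_{X'}$ be the image of $H^1_{\rm cs}(X',\R)$ in $H^1(X',\R)$. The {\it flux} of a nearby Lagrangian, written as the graph of a closed 1-form, is the cohomology class of that form.

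Near a singular point $\rho$ is the radius, and elsewhere $\rho$ is comparable to 1. Estimates such as $T=O(\rho^\mu)$ include the corresponding bounds $\nabla^jT=O(\rho^{\mu-j})$ for the finitely many $j$ we need. We write $\|T\|_{j,\mu}$ for the weighted $C^{j,1/2}$ norm with weight $\rho^\mu$.

\begin{theorem}[Simon {\cite[\S7]{Sim}}]\label{simon}
Suppose an SL cycle $X$ has a tangent cone $K$ at $x$ which has multiplicity one and is smooth away from $0$. Then $K$ is unique, and near $x$ the cycle is a graph over $K$ of size $o(\rho)$.

This is uniform in the following sense. Let SL cycles $X_k\to X$ have the same density as $K$ at points $x_k\to x$. For each $\epsilon>0$ there is $r>0$ such that, for large $k$, $X_k$ is a graph over $K$ of size at most $\epsilon\rho$ in $B_r(x_k)$.
\end{theorem}

Harmonic functions of degree $\mu$ on a cone correspond to eigenfunctions on its link with eigenvalue $\mu(\mu+1)$. Linear functions have eigenvalue 2.

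\begin{theorem}[Haskins \cite{Ha1,Ha2}]\label{haskins}
Let $\Sigma\subset S^5$ be a closed connected embedded surface whose cone is SL. If $\Sigma$ is a sphere, the cone is a plane. If $\Sigma$ is a torus, it has at least six eigenvalues in $(0,6)$, counted with multiplicity, with equality if and only if the cone is $\SU(3)$-congruent to $C$.
\end{theorem}

\subsection{The model fibrations}

For $a\in\R$ define
\[
L_a=\bigl\{z\in\C^3:|z_1|^2-a=|z_2|^2+a=|z_3|^2+|a|,\ z_1z_2z_3\in[0,\infty)\bigr\}.
\]
Then $L_0=C$. For $a\ne0$, $L_a$ is an SL $S^1\times\R^2$ on which $\rho^2\ge2|a|$, and at infinity it is a graph over $C$ of size $O(|a|/\rho)$. The fibres of $F$ are the $L_a+(0,0,c)$ for $a\in\R$ and $c\in\C$, and those of $F'$ are the $-L_a+(0,0,c)$ \cite[\S5]{J}.

Let $\theta_j=\arg z_j$, and put $Y_+=\d\theta_1$ and $Y_-=-\d\theta_2$. For $\pm a>0$ the Liouville form $\frac12\sum|z_j|^2\d\theta_j$ restricts to $aY_\pm$ on $L_a$. As $L_{t^2a}=tL_a$, it follows that $Y_\pm$ is the harmonic 1-form corresponding to $\partial L_a/\partial a$.

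\begin{lemma}\label{liouville}
Let $0<\delta<1$, and let $u$ be a harmonic function.
\begin{itemize}
\item[\rm(a)] Suppose $X$ is compact and irreducible, with singular points as in Theorem \ref{simon}. If $u$ is defined on $X'$ and $\d u=O(\rho^{\delta-1})$, then $u$ is constant.
\item[\rm(b)] If $u$ is defined on $C\setminus\{0\}$, and either $|\d u|\le\rho^{\delta-1}$ everywhere or $|\d u|\le\rho^\delta$ everywhere, then $u$ is constant.
\item[\rm(c)] If $u$ is defined on $L_{\pm1}$ and $\d u=O(\rho^\delta)$, then $u$ is the restriction of an affine function.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), integrate by parts. The boundary terms are $O(\rho^{1+\delta})$. By Theorem \ref{haskins} the only homogeneous harmonic functions on $C$ with degree in $(-1,2)$ are constant or linear, so (b) follows by separation of variables. In (c), regard $u$ as a function on the end of $C$. Then $\Delta_Cu=O(\rho^{\delta-3})$, so $u$ is a harmonic function on this end plus a term $O(\rho^{\delta-1})$. Hence $u$ minus an affine function tends to zero at infinity, and vanishes by the maximum principle.
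\end{proof}

\section{The fibres on a wall}\label{s3}

As in \cite[\S3]{J}, an {\it SL fibration} is a continuous surjection $f:M\to B$ whose fibres are supports of SL cycles. A fibre is {\it nonsingular} if $f$ is a smooth submersion near it, and its components are then 3-tori \cite[Prop.~3.3]{J}. We assume, as the SYZ Conjecture does, that the nonsingular fibres lie over a dense subset of $B$.

\begin{definition}\label{wall}
Let $X=f^{-1}(b)$ be an irreducible fibre with $X\ne X'$. We say $X$ {\it lies on a wall} if $B$ has topological coordinates $(a,s)\in(-1,1)\times D$ centred at $b$, with $D\subset\R^2$ a disc, and there is a bi-Lipschitz homeomorphism
\[
\Phi:X\times D\longrightarrow W=f^{-1}(\{0\}\times D)
\]
with $\Phi(x,0)=x$ and $f(\Phi(x,s))=(0,s)$. Distances in $X$ and $W$ are measured in $M$. We write $\Phi_s=\Phi(\cdot,s)$ and $X_s=\Phi_s(X)$.
\end{definition}

For $F$ the trivialization is $\Phi(z,c)=z+(0,0,c)$. To see why the condition is natural, suppose $f$ is any Lipschitz subanalytic fibration. Then Parusi\'nski's isotopy lemma \cite{Par} provides such a $\Phi$ near each point of a 2-dimensional stratum of the discriminant, outside a subset of dimension at most one.

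\subsection{Tangent cones}

\begin{lemma}\label{bounds}
Each $X_s$ is irreducible, with $(\Phi_s)_*[X]=[X_s]$. If $E=f^{-1}\{a>0\}$, then $\Phi_*([X]\times[D])=\pm\partial[E]$ in a neighbourhood of $W$.
\end{lemma}

\begin{proof}
The connected Lipschitz 3-manifold $\Phi_s(X')$ is dense in $X_s$, and is not disconnected by removing the set $X_s\setminus X_s'$ of dimension at most one. So $X_s$ is irreducible. The constancy theorem gives $(\Phi_s)_*[X]=\pm[X_s]$, and integrating $\Re\Omega$ shows that the sign is $+$.

Work in the component of $f^{-1}((-1,1)\times D)$ containing $W$. As $f$ is surjective and $M$ is compact, $a$ takes both signs there. So $\partial[E]$ is a nonzero flat cycle supported in $W$. By the constancy theorem it equals $k\,\Phi_*([X]\times[D])$ along the connected Lipschitz manifold $\Phi(X'\times D)$, for some $k$. The difference is a flat 5-chain supported in a set of dimension at most three, and so vanishes \cite[4.1.20]{Fed}. Thus $k\ne0$ and $E$ has locally finite perimeter. The boundary of such a set has multiplicity one, so $k=\pm1$.
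\end{proof}

Define a {\it model} to be a pair $(K,\Psi)$, where $K$ is an SL cone in $\C^3$, regarded as a current, and $\Psi:\mathop{\rm supp}K\times\R^2\to\C^3$ is a bi-Lipschitz embedding such that
\begin{itemize}
\item[(i)] $\Psi(z,0)=z$, and each $(\Psi_s)_*K$ is an SL cycle;
\item[(ii)] $\Psi_*(K\times[\R^2])=\pm\partial[E_\infty]$ for some measurable set $E_\infty$.
\end{itemize}

{\it Every tangent cone $K$ of a fibre $X_{s_0}$ is part of a model.} To see this, recentre $\Phi$ at $s_0$, and extend it to a Lipschitz map in local coordinates on $M$. Rescale $M$ and $s-s_0$ by the same factors, those which define $K$. A subsequence of the rescaled maps converges locally uniformly to some $\Psi$. It is bi-Lipschitz on $\mathop{\rm supp}K\times\R^2$, because the supports converge. The pushed-forward currents converge too, giving (i). By Lemma \ref{bounds} the rescaled sets $E$ have locally bounded perimeter, so a subsequence converges in $L^1_{\rm loc}$, giving (ii). The same argument shows that if $(K,\Psi)$ is a model, then every tangent cone of $K$ is part of a model.

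\begin{lemma}\label{planes}
In a model, $K$ has multiplicity one. If a plane $\Pi$ is a summand of $K$, then $\Psi_s(\Pi)=\Pi+\Psi(0,s)$.
\end{lemma}

\begin{proof}
Bi-Lipschitz embeddings preserve multiplicity, so the first claim follows from (ii). As $\Psi_s$ is injective there is no cancellation in $(\Psi_s)_*K$, so $(\Psi_s)_*[\Pi]$ is an SL cycle. Since $\Psi_s(z)-z$ is bounded, its tangent cone at infinity is $[\Pi]$. By monotonicity it is a plane, necessarily parallel to $\Pi$, and it contains $\Psi(0,s)$.
\end{proof}

\begin{proposition}\label{smooth}
Every tangent cone of $X_s$ has multiplicity one and is smooth away from $0$. Each $X_s$ has finitely many singular points, and these correspond under $\Phi_s$.
\end{proposition}

\begin{proof}
Let $K$ be a tangent cone, and $K_1$ a tangent cone of $K$ at a nonzero point. Then $K_1$ is the product of a line with an SL cone in $\C^2$, so it is a sum of planes, any two of which meet exactly in this line. It is part of a model $(K_1,\Psi)$, so it has multiplicity one.

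Suppose it contains two planes $\Pi_1,\Pi_2$. Then $\Pi_1+\Pi_2$ is a hyperplane. The continuous map
\[
\R^2\longrightarrow\C^3/(\Pi_1+\Pi_2)\cong\R,\qquad s\longmapsto\Psi(0,s),
\]
takes the same value at some $s\ne s'$. By Lemma \ref{planes}, $\Psi_s(\Pi_1)$ then meets $\Psi_{s'}(\Pi_2)$, which contradicts injectivity. So $K_1$ is a single plane, and $K\setminus\{0\}$ is smooth by Allard's theorem.

By Theorem \ref{simon} the singular points are isolated, and near each one $X_s$ is homeomorphic to its tangent cone. By Theorem \ref{haskins} and Allard's theorem, the link at a singular point is not a single sphere. So the singular points are exactly those where $X_s$ is not a topological manifold, and homeomorphisms preserve them.
\end{proof}

\subsection{The links are tori}

Let $x_1,\ldots,x_l$ be the singular points of $X$, and fix a countable dense subset of $X$ containing them. Call $s_0\in D$ {\it good} if $s\mapsto\Phi(x,s)$ is differentiable at $s_0$ for every $x$ in this subset. Almost every $s_0$ is good, by Rademacher's theorem. The remaining claims of Theorem A are topological, so we may suppose that $0$ is good.

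\begin{lemma}\label{jacobi}
There are harmonic $1$-forms $\alpha_1,\alpha_2$ on $X'$ and $\Lambda>0$ such that $\alpha_\xi=\xi_1\alpha_1+\xi_2\alpha_2$ is the derivative of $X_s$ at $s=0$ in the direction $\xi\in\R^2$, and
\begin{equation}\label{e1}
\Lambda^{-1}|\xi|\le|\alpha_\xi|\le\Lambda|\xi|\quad\text{everywhere on }X'.
\end{equation}
\end{lemma}

\begin{proof}
Over any compact subset of $X'$, Allard's theorem shows that $X_s$ is the graph of a closed 1-form $\eta_s$ for small $s$. As $\Phi$ is bi-Lipschitz, $|\eta_s|$ is comparable to $|s|$, with constants independent of the subset. By elliptic estimates, $\eta_s/|s|$ subconverges smoothly to a harmonic form as $s\to0$ with $s/|s|\to\xi$. On our dense subset the limit corresponds to the normal part of $\partial_\xi\Phi$. So the limit is unique and depends linearly on $\xi$.
\end{proof}

Each component of each link gives one {\it end} of $X'$. On an end the periods of $\alpha_j$ are $O(\rho)$, and hence zero. So $(\alpha_1,\alpha_2)=\d\zeta$ there, for a map $\zeta$ to $\R^2$ with $\zeta=O(\rho)$.

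\begin{proposition}\label{tori}
Each component of the link at $x_i$ is a torus, and $|\zeta|$ is comparable to $\rho$ near $x_i$ on the corresponding end.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a component. Rescaling $\zeta$ about $x_i$ and taking a subsequence gives a harmonic map to $\R^2$ on the whole cone on $\Sigma$, which is $O(\rho)$ and satisfies \eqref{e1}. By separation of variables it is $\rho\,(u_1,u_2)$, for functions $u_j$ on $\Sigma$. By \eqref{e1}, no nontrivial linear combination of $u_1,u_2$ vanishes at a point together with its derivative.

Consider $\kappa=u_1\d u_2-u_2\d u_1$. If $(u_1,u_2)\ne0$ at $q$, the combination $u_1(q)u_2-u_2(q)u_1$ vanishes at $q$, so its derivative $\kappa(q)$ does not. If $(u_1,u_2)=0$ at $q$, then $u_1,u_2$ are local coordinates, and $\kappa$ has a zero of index $+1$. By the Poincar\'e--Hopf theorem,
\[
\chi(\Sigma)=\#\{u_1=u_2=0\}.
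\]
So the oriented surface $\Sigma$ is a sphere, or a torus on which $(u_1,u_2)$ has no zeros. In the second case $|\zeta|/\rho$ is bounded below, as this applies to every sequence of rescalings.

Suppose $\Sigma$ is a sphere, so that its cone is a plane $\Pi$. Take a model $(K,\Psi)$ at $x_i$. As $0$ is good, $\Psi(0,s)$ is linear in $s$. So $\Psi(\Pi\times\R^2)$ is a linear hyperplane, by Lemma \ref{planes}. Since $x_i$ is singular the link has another component $\Sigma_1$. Linear functions have mean zero on $\Sigma_1$, so some $z\in\Sigma_1$ lies in this hyperplane. But $z=\Psi(z,0)$ and $z\notin\Pi$, which contradicts injectivity.
\end{proof}

\subsection{The topology of the fibre}

\begin{proof}[Proof of Theorem A]
It remains to identify $X'$. The closed forms $\alpha_1,\alpha_2$ define a foliation of $X'$ by curves, without holonomy. By Proposition \ref{tori}, on each end $\zeta$ is a proper submersion over a small punctured disc. So the leaves there are circles, and the leaf space is a connected finite cover of the punctured disc.

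Choose vector fields $v_1,v_2$ with $\alpha_i(v_j)=\delta_{ij}$. Choose $h>0$ which on the ends is a function of $|\zeta|$, equal to $|\zeta|$ when this is small, and which is constant elsewhere. The flows of $hv_1,hv_2$ are complete and preserve the foliation. As $X'$ is connected, together they act transitively on the leaves. So all leaves are circles.

Hence $X'$ is an oriented circle bundle over a closed oriented surface $S$ with $n$ punctures, one for each end. As $n\ge1$ the bundle is trivial. The flat metric $\alpha_1^2+\alpha_2^2$ descends to $S$, with cone angles $2\pi k_j$ for integers $k_j\ge1$. By Gauss--Bonnet, $\chi(S)=\sum(1-k_j)\le0$. A class in $H^1(X',\R)$ vanishes on the ends exactly when it comes from $S$, so $\dim\I_{X'}=b^1(S)$.

Let $N\cong T^3$ be a component of a nonsingular fibre close to $X$. A neighbourhood of $X$ retracts onto $X$, giving a map $r:N\to X$ homotopic in $M$ to the inclusion. Then $r_*[N]=m[X]$, and $m\ne0$ since $\int_N\Re\Omega>0$. Suppose $\beta\in H^1_{\rm cs}(X',\R)$ has nonzero image in $\I_{X'}$. By Poincar\'e duality there is $\gamma\in H^2_{\rm cs}(X',\R)$ with $\int_{X'}\beta\wedge\gamma\ne0$. Regarding $\beta,\gamma$ as classes on $X$, we have
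\[
(r^*\beta\cup r^*\gamma)\cdot[N]=m\int_{X'}\beta\wedge\gamma\ne0,
\]
so $r^*\beta\ne0$. Therefore $b^1(S)\le b^1(N)=3$, and $S$ is a torus.
\end{proof}

Note that $\dim\I_{X'}=2$. By Lemma \ref{liouville}(a) and \eqref{e1}, the classes $[\alpha_1],[\alpha_2]$ are a basis.

\section{Generic walls}\label{s4}

In \cite[Def.~3.6]{J} a property of a fibration is called generic if it holds for a nearby fibration for every nearby K\"ahler form in the same class. We need only the following weaker condition, which involves just the singular fibres and their densities.

\begin{definition}\label{generic}
A wall is {\it generic} if the density $\Theta_i$ of $X_s$ at $\Phi(x_i,s)$ is independent of $s$, and the following holds. Let $\omega_k\to\omega$ smoothly in the K\"ahler class of $\omega$. Then for large $k$ there are continuous families $\{X_{k,s}:s\in D\}$ of SL cycles in $(M,J,\omega_k,\Omega)$, having density $\Theta_i$ at points $x_{i,k,s}$, such that $X_{k,s}\to[X_s]$ and $x_{i,k,s}\to\Phi(x_i,s)$ locally uniformly in $s$.
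\end{definition}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{simon} the tangent cones vary continuously with $s$. So it is enough to treat good $s$, and we may take $s=0$. Let $m$ be the total number of eigenvalues in $(0,6)$ of the links at $x_1,\ldots,x_l$. By Theorems A and \ref{haskins} we have $m\ge6l$, with equality only if every link is connected and every cone is congruent to $C$. Suppose that $m>6l$.

{\it Step 1: choosing the perturbation.} Choose $\nu\in(0,1)$ so that none of the cones has a homogeneous harmonic function with degree in $[1+\nu,2)$. Fix Darboux coordinates at each $x_i$. Let $\mathcal H$ be the weighted H\"older space of functions on $X'$ which on each end at $x_i$ have the form
\[
\text{constant}+\ell_i+O(\rho^{1+\nu}),
\]
where $\ell_i$ is a linear function depending only on $i$. As $X'$ is minimal for $\psi^2g$, $P\ell_i$ is bounded.

By Lockhart and McOwen \cite{LM}, $P$ is Fredholm from $\mathcal H$ to functions of order $\rho^{\nu-1}$, with index $6l-m$. Indeed, the index is zero for weights in $(-1,0)$, and drops by one for each homogeneous harmonic function whose degree is crossed, and we have restored the constants and $6l$ linear functions. The kernel consists of constants, so the cokernel has dimension $1+m-6l\ge2$. Hence there is a nonconstant harmonic function $G$ on $X'$ with $\int G\,Pw=0$ for all $w\in\mathcal H$.

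Choose a compactly supported 1-form $\beta$ on $X'$ with $\int\psi^3\langle\d G,\beta\rangle\ne0$. Since $X'$ is Lagrangian, there is a function $\varphi$ on $M$, vanishing near the $x_i$, with $\d^c\varphi|_{X'}=\beta$. Put $\omega_k=\omega+k^{-1}\d\d^c\varphi$, and let $X_{k,s}$ be as in Definition \ref{generic}.

{\it Step 2: fixing the flux.} Let $Z\subset X'$ be a large compact core. Over $Z$, for small $s$ and large $k$, the cycle $X_{k,s}$ is the graph of a 1-form $\eta_{k,s}$ such that $\eta_{k,s}+k^{-1}\beta_{k,s}$ is closed. Here $\beta_{k,s}$ is the pullback of $\d^c\varphi$ to the graph.

By Theorem \ref{simon}, loops in $X_{k,s}$ over $\partial Z$ shrink within $X_{k,s}$ to its singular points. So the class of this closed form vanishes on $\partial Z$, and lies in $\I_{X'}$. We obtain continuous maps from a small disc to $\I_{X'}\cong\R^2$. They converge uniformly to the flux of $X_s$, whose derivative at $0$ is the isomorphism $\xi\mapsto[\alpha_\xi]$. By degree theory there are $s_k\to0$ at which the class vanishes. Write $X_k,\eta_k$ for $X_{k,s_k},\eta_{k,s_k}$, and let $v_{i,k}\to0$ be the coordinates of $x_{i,k,s_k}$.

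{\it Step 3: estimates on the ends.} Put $t_k=k^{-1}+\|\eta_k\|_{C^0(Z)}+\sum_i|v_{i,k}|$. By Theorem \ref{simon}, near $x_i$ the Lagrangian $X_k-v_{i,k}$ is the graph over $X'$ of a closed form of size $\epsilon_k\rho$, where $\epsilon_k\to0$. This form has zero periods, so it is $\d w_k$ for some $w_k$, and $\|\d w_k\|_{1,\nu}$ is finite. Translation changes $\Omega$ by $O(|v_{i,k}|)$, so the SL equation gives
\[
\|Pw_k\|_{0,\nu-1}\le A\bigl(|v_{i,k}|+\epsilon_k\|\d w_k\|_{1,\nu}\bigr),
\]
with $A$ independent of $k$.

As $1+\nu$ is not the degree of a harmonic function, the weighted elliptic estimate bounds $\|\d w_k\|_{1,\nu}$ by a multiple of $\|Pw_k\|_{0,\nu-1}$ plus the size of $\d w_k$ on a fixed annulus in $Z$. Absorbing the term in $\epsilon_k$ gives $\|\d w_k\|_{1,\nu}=O(t_k)$. Also, on compact subsets of the end, $\eta_k=\d w_k+\omega'(v_{i,k},\cdot)+o(t_k)$.

{\it Step 4: the limit.} After passing to a subsequence, $\eta_k/t_k\to\eta$ locally on $X'$, $v_{i,k}/t_k\to v_i$ and $1/(kt_k)\to t$. These limits are not all zero. They satisfy
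\[
\d^*(\psi^3\eta)=0,\qquad\eta+t\beta=\d w,
\]
where $w\in\mathcal H$ has linear parts $\ell_i=\omega'(v_i,\cdot)$. Then $Pw=t\,\d^*(\psi^3\beta)$, and pairing with $G$ gives $t=0$. So $w$ is constant by Lemma \ref{liouville}(a), and $\eta=0$. Hence $\ell_i$ vanishes on the tangent cone at $x_i$, which is therefore invariant under translation along $v_i$. As its singularity is isolated, $v_i=0$. This is a contradiction.
\end{proof}

\section{Persistence of Joyce's model}\label{s5}

\subsection{Nondegenerate fibres}

In $F$ the singular points move along the $z_3$-axis. After a perturbation we must allow this plane to tilt.

\begin{definition}
Let $V\subset\C^3$ be a real 2-plane with basis $v_1,v_2$, and put $\ell_j=\omega'(v_j,\cdot)$. Call $V$ {\it admissible} if
\begin{itemize}
\item[(a)] the sets $L_a+v$, for $a\in\R$ and $v\in V$, are pairwise disjoint;
\item[(b)] $\d\ell_1\wedge\d\ell_2\wedge Y_\pm$ is nowhere zero on $L_{\pm1}$, and on $C\setminus\{0\}$ these two forms are nowhere zero and have the same sign.
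\end{itemize}
\end{definition}

The $z_3$-axis is admissible. Here (a) holds because $F$ is a fibration. For (b), note that $(z_3,\theta_1)$ are coordinates on $L_1$ and on $C\setminus\{0\}$, that $(z_3,\theta_2)$ are coordinates on $L_{-1}$, and that $Y_+-Y_-=-\d\theta_3$ on $C$.

\begin{definition}\label{nondeg}
Let $X$ be a compact irreducible SL 3-fold with $\dim\I_{X'}=2$. Suppose it has conical singularities $x_1,\ldots,x_n$ in the sense of \cite[Def.~2.9]{J}, with cones $\epsilon_iC$, where $\epsilon_i=\pm1$. We call $X$ {\it nondegenerate} if there are harmonic 1-forms $\alpha_1,\alpha_2,\alpha_+,\alpha_-$ on $X'$ such that
\begin{itemize}
\item[(i)] $\alpha_1\wedge\alpha_2\wedge\alpha_\pm>0$ on $X'$;
\item[(ii)] near $x_i$ we have $\alpha_j=\d\ell^i_j+O(\rho^\delta)$ and $\alpha_\pm=Y_\pm+O(\rho^{\delta-1})$, where $\delta>0$, and $\ell^i_1,\ell^i_2$ come from a basis $v^i_1,v^i_2$ of an admissible plane $V_i$.
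\end{itemize}
\end{definition}

Think of $\alpha_1,\alpha_2$ as the derivatives of the fibres along the wall, and of $\alpha_\pm$ as the one-sided derivatives across it. Then (i) says that the fibration is a submersion along $X'$ from each side. When $V_i$ is the $z_3$-axis, (ii) says that it agrees with $F$ or $F'$ to leading order at $x_i$.

\begin{theorem}\label{main}
Let $X$ be nondegenerate. Let $(J^\sigma,\omega^\sigma,\Omega^\sigma)$ be a smooth finite-dimensional family of deformations of $(J,\omega,\Omega)$, such that $[\omega^\sigma]$ vanishes on $H_2(X,\R)$ and $[\Im\Omega^\sigma]\cdot[X]=0$. Then there is a ball $U$ about $0$ in $\R\times\R^2$ and, for small $\sigma$, a proper Lipschitz SL fibration $f^\sigma:M^\sigma\to U$, where $M^\sigma$ is open and contains a fixed neighbourhood of $X$. The fibres $N^\sigma_{a,c}$ vary continuously with $(\sigma,a,c)$, with $N^0_{0,0}=X$, and
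\begin{itemize}
\item[\rm(i)] $N^\sigma_{a,c}$ is a nonsingular fibre if $a\ne0$;
\item[\rm(ii)] $N^\sigma_{0,c}$ is nondegenerate, with $n$ singular points;
\item[\rm(iii)] near the $i$th singular point $f^\sigma$ is topologically conjugate to $F$ or $F'$. Its fibres, rescaled about this point, converge to the $\epsilon_iL_a+v$, for $v$ in an admissible plane close to $V_i$.
\end{itemize}
\end{theorem}

The proof occupies the rest of this section. All constants are independent of the small parameters $\sigma,a,c$.

\subsection{Constructing the fibres}

As $C$ is stable, Joyce's deformation theorem \cite[Th.~7.9, Cor.~7.10]{J2} applies. For small $p=(\sigma,c)$ it gives SL 3-folds $X_p$ with the same cones as $X$, and with flux $c_1[\alpha_1]+c_2[\alpha_2]$ relative to $X_{(\sigma,0)}$. In Darboux coordinates at the singular point $x_i(p)$, $X_p$ is the graph over $\epsilon_iC$ of the derivative of a function of order $\rho^{2+\delta}$, for some $\delta\in(0,1)$. The points, coordinates and functions depend smoothly on $p$. We take the same small $\delta$ here and in Definition \ref{nondeg}.

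At $p=0$ the derivative $\partial X_p/\partial c_j$ is a bounded harmonic form cohomologous to $\alpha_j$, so it equals $\alpha_j$ by Lemma \ref{liouville}(a). Comparing linear parts gives
\begin{equation}\label{e2}
\partial x_i/\partial c_j\big|_{p=0}=v^i_j.
\end{equation}

Extend the graphing functions to Hamiltonians on $\C^3\setminus\{0\}$, using a dilation-invariant cut-off, and compose the Darboux charts with their time one flows. This gives symplectic charts $\Upsilon_i^p:B_R\to M$, smooth away from $0$, which take $\epsilon_iC$ to $X_p$. In these charts the metric and $\Omega^\sigma$ are flat up to $O(\rho^\delta)$, apart from a positive constant factor in $\Omega^\sigma$.

Choose closed forms $\beta_\pm$ on $X'$, cohomologous to $\alpha_\pm$ and equal to $Y_\pm$ on the ends. Let $\pm a>0$. For $R/2\le\rho\le R$, $\epsilon_iL_a$ is the graph of $aY_\pm$ plus an exact form of size $O(a^2)$. Cutting off the exact form, we join the $\Upsilon^p_i(\epsilon_iL_a)$ to the graph of $a\beta_\pm$ over the rest of $X_p$. The result is a compact connected Lagrangian $\hat N^\sigma_{a,c}$ homologous to $X$.

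It has bounded geometry at scale $\rho$, and so has a Lagrangian neighbourhood of width comparable to $\rho$. Its error $e=*(\Im\Omega^\sigma|_{\hat N})$ satisfies
\begin{equation}\label{e3}
e=O(|a|\rho^{\delta-2}).
\end{equation}
This is clear where $\rho$ is comparable to 1. In the charts, the non-flat part of $\Im\Omega^\sigma$ is $O(\rho^\delta)$, which gives \eqref{e3} where $\rho^2$ is comparable to $|a|$. Elsewhere we use that this part vanishes on $\epsilon_iC$, over which $\epsilon_iL_a$ is a graph of relative size $|a|/\rho^2$.

Let $\chi_i$ be a fixed cut-off function supported in the $i$th chart and equal to 1 near its centre.

\begin{lemma}\label{linear}
Let $N$ be $\hat N^\sigma_{a,c}$, or a graph over it of size $O(|a|\rho^{\delta-1})$, identified with $\hat N^\sigma_{a,c}$. Let $k=0$ or $1$. For small $(\sigma,a,c)$, every function $u$ on $N$ can be written $u=w+\sum\chi_i\ell_i$, where the $\ell_i$ are linear and are zero if $k=0$, so that
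\[
\textstyle\sum_i|\ell_i|+\|\d w\|_{1,\delta+k-1}\le A\,\|Pu\|_{0,\delta+k-2}.
\]
\end{lemma}

\begin{proof}
If $k=1$, define $\ell_i$ by making $\d w$ $L^2$-orthogonal to the derivatives of linear functions on $\epsilon_iL_a\cap\{\rho^2\le4|a|\}$. Linear functions are harmonic on $L_a$, and the metric of $N$ differs from that of $\epsilon_iL_a$ by $O(\rho^\delta)$. So $P(\chi_i\ell_i)=O(|\ell_i|\rho^{\delta-1})$.

If the estimate fails, there is a sequence with $(\sigma,a,c)\to0$ along which the left side is 1 and the norm of $Pu$ tends to zero. A subsequence of $\d u$ converges locally on $X'$, and the limit is zero by Lemma \ref{liouville}(a). For $k=1$ the limit of $\d\ell_i$ is then $O(\rho^\delta)$ on the cone, so $\ell_i\to0$. In both cases, therefore, the norm of $Pw$ tends to zero.

By the Schauder estimates there are points $y$ at which $\rho^{1-\delta-k}|\d w|$ is bounded below. Rescale by $\rho(y)$ and pass to a subsequence. We obtain a nonconstant harmonic function $w_\infty$ with $|\d w_\infty|\le\rho^{\delta+k-1}$, defined on $X'$, on $\epsilon_iC\setminus\{0\}$, or on a dilate of $\epsilon_iL_{\pm1}$. Lemma \ref{liouville} excludes the first two cases, and in the third shows that $w_\infty$ is affine. This contradicts the growth bound if $k=0$, and the orthogonality if $k=1$.
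\end{proof}

The graph of $\d u$ over $\hat N^\sigma_{a,c}$ is SL when $Pu=e+Q(\d u)$. Here $Q$ consists of terms at least quadratic in $\d u/\rho$ and $\nabla\d u$, and linear terms whose coefficients are controlled by $e$. Both $e$ and $Q(\d u)$ have integral zero, since $[\Im\Omega^\sigma]\cdot[X]=0$. As $\rho^2\ge2|a|$, on any ball $\|\d u\|_{1,\delta-1}\le A_1|a|$ we have
\[
\|Q(\d u)-Q(\d u')\|_{0,\delta-2}\le A_2|a|^{\delta/2}\|\d u-\d u'\|_{1,\delta-1}.
\]
By \eqref{e3}, Lemma \ref{linear} with $k=0$, and the contraction mapping theorem, there is a solution. By elliptic regularity it satisfies
\begin{equation}\label{e4}
\d u=O(|a|\rho^{\delta-1}).
\end{equation}

Let $N^\sigma_{a,c}$ be its graph, and put $N^\sigma_{0,c}=X_p$. This family is smooth for $a\ne0$ by the implicit function theorem, and continuous at $a=0$ by \eqref{e4}.

\subsection{The derivatives of the family}

Write $b=(a,c)$, with $\pm a>0$. Let $\alpha_1^b,\alpha_2^b,\alpha_3^b$ be the harmonic forms on $N^\sigma_b$ given by differentiating in $c_1,c_2,a$.

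\begin{proposition}\label{derivs}
In the $i$th chart,
\[
\alpha^b_j=\d\ell^{i,b}_j+O(\rho^\delta)\quad(j=1,2),\qquad\alpha^b_3=Y_\pm+O(\rho^{\delta-1}),
\]
with $\ell^{i,b}_j$ linear. As $(\sigma,b)\to0$ with $\pm a>0$, we have $\ell^{i,b}_j\to\ell^i_j$, and $(\alpha^b_1,\alpha^b_2,\alpha^b_3)\to(\alpha_1,\alpha_2,\alpha_\pm)$ locally on $X'$. For small $(\sigma,b)$ the forms $\alpha_1^b,\alpha_2^b,\rho\alpha_3^b$ are uniformly linearly independent at every point.
\end{proposition}

\begin{proof}
The manifold $N_b^\sigma$ is a compact core of $X'$ with solid tori attached, so a class in $H^1(N^\sigma_b,\R)$ is determined by its restriction to the core. There the flux is $c_1[\alpha_1]+c_2[\alpha_2]+a[\alpha_\pm]$.

Hence $\alpha^b_j=\beta_j+\d u_j$ for $j=1,2$, where $\beta_j$ is a fixed compactly supported representative of $[\alpha_j]$. Also $\alpha^b_3=\beta_3+\d u_3$, where $\beta_3$ is $Y_\pm$ near the centres of the charts and is uniformly smooth elsewhere. Then $Pu_j=O(1)$ for $j=1,2$. Since $Y_\pm$ is harmonic on $L_a$, we have $Pu_3=O(\rho^{\delta-2})$. Lemma \ref{linear}, with $k=1$ and $k=0$ respectively, gives the expansions, with $\ell^{i,b}_j$ bounded.

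Any limit of these forms is harmonic, and differs from $\alpha_j$ or $\alpha_\pm$ by an exact form of order $\rho^{\delta-1}$. The difference vanishes by Lemma \ref{liouville}(a), which gives both convergence statements. Finally, independence on $\{\rho\le r_0\}$, for a small fixed $r_0$, follows from the expansions, admissibility and scale invariance. On $\{\rho\ge r_0\}$ it follows from convergence and Definition \ref{nondeg}(i).
\end{proof}

\subsection{The fibres are disjoint}

\begin{proposition}\label{disjoint}
There is $\lambda>0$ such that $\dist(y,N^\sigma_{b'})\ge\lambda|b-b'|$ for all small $\sigma,b,b'$ and all $y\in N^\sigma_b$.
\end{proposition}

\begin{proof}
By continuity we may assume $a,a'\ne0$. If the claim fails, there is a sequence with $(\sigma,b,b')\to0$ and $\dist(y,N^\sigma_{b'})=o(|b-b'|)$. Put
\[
r=\rho(y),\qquad\tau=|c-c'|/r+|a-a'|/r^2.
\]
We pass to subsequences freely.

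{\it Case 1: $\tau\to0$.} Rescale by $1/r$. Near $y$, all the fibres over the segment from $b$ to $b'$ converge smoothly, as single sheets, to the same limit. This is a piece of $X'$, of $\epsilon_iC\setminus\{0\}$, or of a dilate of $\epsilon_iL_{\pm1}$.

Transport $y$ along the segment by the normal velocity of the family, to a point $y'\in N^\sigma_{b'}$. The rescaled velocity is $O(\tau)$, so the path stays near $y$, and it continues across $a=0$ if necessary. By Proposition \ref{derivs}, $(y'-y)/(r\tau)$ converges to the normal vector corresponding to a combination
\[
\xi_1\alpha_1+\xi_2\alpha_2+\xi_+\alpha_++\xi_-\alpha_-,
\]
where on the cone or its smoothings we read $\d\ell^i_j,Y_\pm$ for $\alpha_j,\alpha_\pm$.

The coefficients are not all zero, and $\xi_+\xi_-\ge0$, because $a$ is monotone along the segment. If the limit is a dilate of $\epsilon_iL_{\pm1}$, then $\xi_\mp=0$. So the combination is nonzero, by Definition \ref{nondeg}(i) or by part (b) of admissibility. As $N^\sigma_{b'}$ is a single nearly flat sheet through $y'$, the distance $\dist(y,N^\sigma_{b'})$ is comparable to $r\tau$. This is at least a fixed multiple of $|b-b'|$, a contradiction.

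{\it Case 2: $\tau$ is bounded below.} Then $r\to0$, so $y$ lies in the $i$th chart for some $i$. Rescale about $x_i(\sigma,c)$ by $1/r'$, where $r'=\max(r,|c-c'|,|a'|^{1/2})$. By \eqref{e2} and \eqref{e4} the two fibres converge locally, in the Hausdorff sense, to $\epsilon_iL_{a_0}$ and $\epsilon_iL_{a_1}+v$, with $v\in V_i$.

If $a_0=a_1$ and $v=0$, then $|c-c'|=o(r')$ and $|a-a'|=o(r'^2)$. As $|a|\le r^2$, this forces $r'=O(r)$ and $\tau\to0$, which is excluded. So the limits are disjoint, by part (a) of admissibility. The rescaled points $y$ converge to a point of the first limit. Hence $\dist(y,N^\sigma_{b'})$ is at least a fixed multiple of $r'$, and so of $|b-b'|$, again a contradiction.
\end{proof}

The same two cases, applied to the families $L_a+v$ for a sequence of planes tending to an admissible plane, show that admissibility is an open condition.

\begin{proof}[Proof of Theorem \ref{main}]
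Let $\mathcal N$ be the total space of the family $\hat N^\sigma_{a,c}$ over $U$, with $\hat N^\sigma_{0,c}=X_p$. Near the $i$th singular point it consists of triples $(z,a,c)$ with $z\in\epsilon_iL_a$. Identify $\R^2$ with $\C$. The map $(z,a,c)\mapsto z+(0,0,c)$ takes this part of $\mathcal N$ homeomorphically to an open set in $\C^3$, and takes the projection $\mathcal N\to U$ to $F$ or $F'$. So $\mathcal N$ is a topological 6-manifold, which we may take to be independent of $\sigma$.

Our construction gives a continuous map $\mathcal N\to M$ taking each fibre onto $N^\sigma_b$. It is injective by Proposition \ref{disjoint}. By invariance of domain it is a homeomorphism onto an open set $M^\sigma$. It depends continuously on $\sigma$, so by degree theory $M^\sigma$ contains a fixed neighbourhood of $X$. This defines $f^\sigma$, which is proper, and is Lipschitz by Proposition \ref{disjoint}.

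Part (i) follows from Proposition \ref{derivs}. Letting $a\to0_\pm$ in that proposition, with $p$ fixed, gives the forms required for (ii). The conjugacy in (iii) has just been constructed, and the rescaled limits are found as in Case 2 above.
\end{proof}

\subsection{Discussion}

The fibres we have constructed are locally unique. Suppose an SL 3-fold is the graph of $\d u'$ over $\hat N^\sigma_{a,c}$, with $\d u'/\rho$ and $\nabla\d u'$ small. Then $u-u'$ satisfies a linear elliptic equation with no zeroth order term, and is constant by the maximum principle. So if the fibres of a given fibration $f$ approximate the model near $X$ in this sense, then they are the fibres of $f^0$, and the $f^\sigma$ are deformations of $f$.

The cohomological conditions in Theorem \ref{main} are automatic when only $\omega$ varies in its class. This is the setting of \cite[Conj.~5.5]{J}. The theorem applies equally to families of Ricci-flat metrics that satisfy these conditions.

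\section{Conclusions}\label{s6}

For fibres on a wall, the topological picture in \cite{J} is forced by the fibration property. Higher genus cones, double points, singular curves and branch points cannot occur. On a generic wall the cones are forced as well, and Joyce's model is stable.

We have not shown that any given Calabi--Yau 3-fold admits an SL fibration. Nor do we treat reducible fibres, or families that are not bi-Lipschitz. Two further questions seem natural.

The first is whether Theorem B holds without genericity. Essentially, this asks whether $C$ is the only SL $T^2$-cone whose translates by some 2-plane are pairwise disjoint.

The second is the stability of the codimension two model of \cite[Conj.~6.7]{J}, in which two singular points merge at the edge of a wall. Our estimates are not uniform as that edge is approached.

\begin{thebibliography}{99}
\bibitem{All} W.K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
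\bibitem{Alm} F.J. Almgren, {\it Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{BL} H. Blum and Y. Liu, {\it Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.
\bibitem{Eng} G. Englebert, {\it Conically singular Cayley submanifolds III: Fibrations}, preprint, 2024.
\bibitem{Fed} H. Federer, {\it Geometric Measure Theory}, Springer, 1969.
\bibitem{Gro} M. Gross, {\it Special Lagrangian fibrations II: Geometry}, math.AG/9809072.
\bibitem{HL} R. Harvey and H.B. Lawson, {\it Calibrated geometries}, Acta Math. 148 (1982), 47--157.
\bibitem{Ha1} M. Haskins, {\it Special Lagrangian cones}, Amer. J. Math. 126 (2004), 845--871.
\bibitem{Ha2} M. Haskins, {\it The geometric complexity of special Lagrangian $T^2$-cones}, Invent. Math. 157 (2004), 11--70.
\bibitem{HK} M. Haskins and N. Kapouleas, {\it Special Lagrangian cones with higher genus links}, Invent. Math. 167 (2007), 223--294.
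\bibitem{Ima} Y. Imagi, {\it Surjectivity of a gluing construction in special Lagrangian geometry}, arXiv:1112.4309.
\bibitem{J} D. Joyce, {\it Singularities of special Lagrangian fibrations and the SYZ Conjecture}, Comm. Anal. Geom. 11 (2003), 859--907.
\bibitem{J2} D. Joyce, {\it Special Lagrangian submanifolds with isolated conical singularities. II. Moduli spaces}, math.DG/0211295.
\bibitem{J5} D. Joyce, {\it Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. 63 (2003), 279--347.
\bibitem{Li} Y. Li, {\it Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem{LM} R.B. Lockhart and R.C. McOwen, {\it Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985), 409--447.
\bibitem{McL} R.C. McLean, {\it Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.
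\bibitem{Par} A. Parusi\'nski, {\it Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 661--696.
\bibitem{Sim} L. Simon, {\it Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, {\it Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996), 243--259.
\end{thebibliography}
\end{document}
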